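\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite,fullpage}
\usepackage[linktocpage]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{deff}[thm]{Definition}

\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\Ex{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\B{\mathcal{B}}
\def\Cal{\mathcal{C}}
\def\Br{\mathcal{D}}
\def\Ha{\mathcal{H}}
\def\e{\varepsilon}
\def\O{\Omega}
\def\la{\lambda}
\def\s{\sigma}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\na}[1]{\|#1\|_{H^{-a}}}

\title{Counting the stairs in total variation based image reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
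\maketitle

\begin{abstract}
We study the staircasing phenomenon for total variation regularized inverse problems with Gaussian white noise, in the continuous setting and in any dimension $N\geq2$. For every injective operator for which the data term is continuous, we prove that the minimizer is almost surely piecewise constant with finitely many plateaus, whatever the original image. This covers the Radon transform, convolutions and partial Fourier transforms. We then count the plateaus. Let $\s$ be the noise level and $\la$ the regularization parameter. If the operator smooths by exactly $a$ derivatives, the expected number of plateaus is of order $(\s/\la)^{2N/(2a+2-N)}$ for all $\la$ below an explicit threshold. In the plane, for $a\leq1/2$, it equals Stein's degrees of freedom, and we find its order for every $\la$ when the noiseless reconstruction is a smooth ramp. For tomography this order is $\max\{\s^4\la^{-4},\s^{-2/7}\la^{-3/7},\s^{-1/2}\}$.
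\end{abstract}

\textbf{AMS:} 49Q20, 65J20, 60G15, 44A12, 68U10.

\section{Introduction}

Since the work of Rudin, Osher and Fatemi \cite{ROF}, the total variation has been a standard regularizer in imaging. It preserves edges, but it also replaces smooth variations of intensity by flat zones separated by artificial edges. This is the \textit{staircasing effect}. Our purpose is to prove that in noisy inverse problems these zones fill the whole image, and to count them.

An image $u_0:\O\subset\R^N\to\R$ is observed through a linear operator $A$ with values in a Hilbert space:
\[
g=f+\s\xi,\qquad f=Au_0,
\]
where $\xi$ is a Gaussian white noise and $\s>0$. The reconstruction $u$ minimizes over $BV(\O)$ the energy
\begin{equation}\label{energy}
\E(v)=\la\int_\O|Dv|+\frac12\|Av\|^2-\sca{g}{Av},
\end{equation}
where $\la>0$. This is penalized least squares with the infinite constant $\frac12\|g\|^2$ removed. See \cite{AlamoMunk} for the statistical side of this observation model.

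In dimension one, staircasing was analyzed by Ring \cite{Ring}. Briani, Chambolle, Novaga and Orlandi \cite{BCNO} showed that it occurs almost everywhere when a Wiener process is added to the signal. In the discrete setting, Nikolova \cite{Nikolova} traced it to the non-smoothness of the regularizer. For continuous denoising with $N\geq2$, Jalalzai \cite{Jalalzai} proved that flat zones form at the extrema and studied how they vary with $\la$; see also \cite{CDPP}. He closed his paper with two questions. What happens in the presence of a convolution, a Radon transform or a Fourier transform? Does staircasing occur almost everywhere for noisy images?

For inverse problems, piecewise constant solutions are known in some particular situations. With finitely many measurements, the representer theorems of \cite{Boyer,BC} give one such solution, with a bound on its complexity that grows with the number of measurements. For analytic kernels, Garnett, Le and Vese \cite{GLV} obtained step functions when the kernel and the datum are radial. De Castro, Duval and Petit \cite{DDP} proved that a planar image which is already piecewise constant keeps its structure at low noise, for smooth operators and under a non-degenerate source condition.

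We treat Jalalzai's two questions together. Theorem \ref{thm:finite} says that $u$ is almost surely constant on each of \textit{finitely many} connected open sets, called plateaus, which cover $\O$ up to a closed set of finite $(N-1)$-dimensional measure. Nothing is assumed on $f$, $\s$ or $\la$. The operator only has to be injective and to make the last term of \eqref{energy} continuous. Thus the gradient of the reconstruction consists of jumps only, even when $u_0$ is smooth. Among the operators that smooth by exactly $a\geq0$ derivatives, the theorem applies when
\[
\beta:=a+1-N/2>0.
\]
For the other ones, which include the identity, the energy is unbounded from below. In the plane, any positive amount of smoothing is enough.

We then estimate the number $K(u)$ of plateaus. For the same operators and in every dimension, Theorem \ref{thm:count} gives
\[
\Ex K(u)\asymp(\s/\la)^{N/\beta}
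\]
for all $\la$ below an explicit threshold, and an upper bound above it. Here $\asymp$ means equality up to constant factors.

Section \ref{sec:plane} goes further in the plane, for $0<a\leq1/2$. We prove the identity $\Ex K(u)=\s^{-1}\Ex\sca{\xi}{Au}$ and use it to count the stairs that the noise carves into a smooth ramp (Theorems \ref{thm:dof} and \ref{thm:ramp}). There are three regimes. For the Radon transform they read
\[
\Ex K(u)\asymp
\begin{cases}
\s^4\la^{-4}&\text{if }\la\leq\s^{6/5},\\
\s^{-2/7}\la^{-3/7}&\text{if }\s^{6/5}\leq\la\leq\s^{1/2},\\
\s^{-1/2}&\text{if }\la\geq\s^{1/2}.
\end{cases}
\]

The starting point of the proofs comes from statistics. In finite dimension, Stein's formula \cite{Stein} computes the mean dimension of the face selected by a polyhedral regularizer; see Meyer and Woodroofe \cite{MW} and Tibshirani and Taylor \cite{TT}. As far as we know, the idea that least squares in white noise selects finite-dimensional faces of a convex set goes back to Tsirelson \cite{Tsirelson}. The faces of the total variation ball are described in \cite{DDP} for planar problems with square integrable dual certificates. The lower bounds need other arguments, since the total variation is not polyhedral and the motion of the edges could account for the degrees of freedom. In general we show that a bounded shift of the noise creates a plateau in a prescribed ball. In the plane, for $a\leq1/2$, we show that the edges contribute nothing.

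\section{Mathematical preliminaries}

Throughout, $\O\subset\R^N$ is a bounded connected open set with Lipschitz boundary and $N\geq2$. We refer to \cite{AFP} for functions of bounded variation and to \cite{LT} for Gaussian processes. The positive constants $c,C$ may change from line to line and never depend on $\s$ or $\la$, unless a fixed datum is under discussion.

\subsection{Operators and white noise}

We write $TV(v)=|Dv|(\O)$, $\|v\|_{BV}=\|v\|_{L^1}+TV(v)$, $P(E,U)=|D\chi_E|(U)$ and $P(E)=P(E,\O)$. By $\partial E$ we mean the support of $D\chi_E$ in $\O$. Functions on $\O$ are extended by zero, and then $|Dv|(\R^N)\leq C\|v\|_{BV}$. The space $BV_c(U)$ consists of the $BV$ functions with compact support in $U$. The unit ball $\B$ of $BV(\O)$ always carries the $L^1$ distance, for which it is compact.

Let $Y$ be a separable real Hilbert space with norm $\|\cdot\|$ and orthonormal basis $(e_n)$. White noise is defined by $\sca{\xi}{h}=\sum_n\xi_n\sca{e_n}{h}$, with independent standard Gaussian variables $\xi_n$. We consider three assumptions on a linear map $A:BV(\O)\to Y$.
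\begin{itemize}
\item[(H0)] $A$ is injective and the process $(\sca{\xi}{Av})_{v\in\B}$ has a version with continuous paths.
\item[(H1)] $A$ is injective and $\|Av\|\leq C\na{v}$, where $\beta=a+1-N/2>0$.
\item[(H2)] (H1) holds and $\|Av\|\geq c\na{v}$, with the same $a$.
\end{itemize}
Sobolev norms are taken on $\R^N$. The Radon transform satisfies (H2) with $a=(N-1)/2$, so that $\beta=1/2$ in every dimension \cite[Theorem II.5.1]{Natterer}. Assumption (H1) holds for limited-angle tomography, for the convolution with any nonzero kernel whose Fourier transform is $O((1+|k|)^{-a})$, and for the Fourier transform restricted to a bounded set of positive measure. These operators are injective because $\hat v$ is analytic.

The next lemma shows that (H1) implies (H0).

\begin{lem}\label{lem:noise}
Let $A:BV(\O)\to Y$ be linear, not necessarily injective.
\begin{itemize}
\item[(i)] Suppose that $(\sca{\xi}{Av})_{v\in\B}$ has a continuous version. Then $A$ is continuous on $\B$, and the series $\sum_n\xi_n\sca{e_n}{Av}$ converges in $C(\B)$, almost surely and in mean square. For every $\e>0$ there is a random variable $X_\e$ with finite moments of all orders such that, almost surely,
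\[
|\sca{\xi}{Av}|\leq\e\|v\|_{BV}+X_\e\|Av\|\qquad\text{for all }v\in BV(\O).
\]
\item[(ii)] If $\|Av\|\leq C_0\na{v}$ with $\beta>0$, then (i) applies, and $\Ex X_\e^2\leq C\e^{-N/\beta}$ for $\e\leq1$, where $C=C(\O,a,C_0)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Centered Gaussian variables that tend to zero almost surely have variances tending to zero, so $A$ is continuous on $\B$. The continuous version is a Gaussian vector in $C(\B)$, square integrable by Fernique's theorem. The partial sums are its conditional expectations given $\xi_1,\dots,\xi_n$, and they converge to it by the martingale convergence theorem. Set
\[
X_\e=\sup\big\{(\sca{\xi}{Av}-\e)_+/\|Av\|\ :\ v\in\B,\ Av\neq0\big\}.
\]
The inequality follows by homogeneity. If the remainder of order $n$ of the series is at most $\e$ on $\B$, then $X_\e^2\leq\xi_1^2+\dots+\xi_n^2$. So $X_\e$ is almost surely finite. It is the positive part of a countable supremum of Gaussian variables of variance one. By Gaussian concentration, it exceeds its median by more than $t$ with probability at most $e^{-t^2/2}$.

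(ii) The set $\B$ is bounded in the Besov space $B^1_{1,\infty}(\R^N)$ and its elements have a common compact support. Since $\beta>0$, it can be covered by $\exp(Cr^{-N/(a+1)})$ balls of radius $r$ in $H^{-a}$ \cite[Section 3.3]{ET}. In particular $A$ is continuous on $\B$. As $N/(a+1)<2$, Dudley's theorem gives a continuous version and the bound
\[
\Ex\sup\{\sca{\xi}{Av}:v\in\B,\ \|Av\|\leq r\}\leq C_1r^{\beta/(a+1)}.
\]
Choose $r$ so that the right-hand side equals $\e/2$. With probability at least $1/2$ the supremum is at most $\e$, and then $X_\e\leq\e/r$ by homogeneity. Hence the median of $X_\e$ is at most $\e/r=C\e^{-N/(2\beta)}$.
\end{proof}

From now on (H0) is in force. Since $A1\neq0$, the Poincar\'e inequality gives
\begin{equation}\label{poincare}
\|v\|_{BV}\leq C\big(TV(v)+\|Av\|\big).
\end{equation}
After a change of $X_\e$ that preserves its moment bounds, we therefore have
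\begin{equation}\label{noise}
|\sca{\xi}{Av}|\leq\e\,TV(v)+X_\e\|Av\|\qquad\text{for all }v\in BV(\O).
\end{equation}

\subsection{The minimizer and its level sets}

The datum enters the energy only through the linear form $v\mapsto\sca{g}{Av}$. We call $g$ \textit{admissible} if for every $\e>0$ this form is bounded by $\e\,TV(v)+C_\e\|Av\|$ for some $C_\e$. The form is then continuous on $\B$. For any $f\in Y$, the datum $f+\s\xi$ is admissible whenever the series of Lemma \ref{lem:noise} converges uniformly. This event has probability one and is unaffected by changing finitely many $\xi_n$.

\begin{prop}\label{prop:min}
For admissible $g$, the energy \eqref{energy} has a unique minimizer $u=u(g)$. With $\eta(v)=\la^{-1}\sca{g-Au}{Av}$, it is characterized by
\begin{equation}\label{EL}
|\eta(v)|\leq TV(v)\quad\text{for all }v\in BV(\O),\qquad\eta(u)=TV(u).
\end{equation}
If $h\in Y$ and $u',\eta'$ correspond to $g+h$, then
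\begin{equation}\label{firm}
\la(\eta'-\eta)(v)=\sca{h-A(u'-u)}{Av},\qquad\|A(u'-u)\|^2\leq\sca{h}{A(u'-u)}.
\end{equation}
In particular, $A(u'-u)$ and $h-A(u'-u)$ both have norm at most $\|h\|$.
\end{prop}

\begin{proof}
The energy is coercive by admissibility and \eqref{poincare}, so the direct method applies. It is strictly convex because $A$ is injective. Minimality is equivalent to $TV(v)\geq TV(u)+\eta(v-u)$ for all $v$, which is \eqref{EL} by homogeneity. The inequality in \eqref{firm} is $(\eta'-\eta)(u'-u)\geq0$.
\end{proof}

By compactness and uniqueness, $u(f+\s\xi)$ is the limit in $L^1$ of the minimizers obtained by truncating the noise. It is thus a measurable function of $(\xi_n)$.

We say that $E\subset\O$ is \textit{calibrated} by $\eta$ if it has finite perimeter and $\eta(\chi_E)=P(E)$. Let $\Cal$ be the family of these sets, modulo negligible sets. It contains $\emptyset$ and $\O$. It is stable under finite unions and intersections, by \eqref{EL} and the inequality between measures
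\begin{equation}\label{submod}
|D\chi_{E\cup F}|+|D\chi_{E\cap F}|\leq|D\chi_E|+|D\chi_F|.
\end{equation}

For almost every $s$, the set $\{u>s\}$ is calibrated. Indeed, let $u_{s,t}=\max(s,\min(u,t))$ for $s<t$. The coarea formula gives $TV(u)=TV(u_{s,t})+TV(u-u_{s,t})$, so \eqref{EL} forces
\[
\eta(u_{s,t}-s)=TV(u_{s,t})=\int_s^tP(\{u>r\})\,dr.
\]
It remains to divide by $t-s$ and let $t\downarrow s$ at a Lebesgue point of the integrand.

\begin{lem}[Density estimates]\label{lem:density}
Let $B=B(x,r)\Subset\O$ and suppose that $|\eta(w)|\leq\frac12TV(w)$ for all $w\in BV_c(B)$. Then every $E\in\Cal$ satisfies $P(E,B)\leq Cr^{N-1}$. If $x\in\partial E$, then also
\[
\min(|E\cap B|,|B\setminus E|)\geq cr^N,\qquad P(E,B)\geq cr^{N-1}.
\]
The constants depend only on $N$.
\end{lem}

\begin{proof}
We follow the classical argument. If $E\triangle F\Subset B$, then
\[
P(E)-P(F)\leq\eta(\chi_E-\chi_F)\leq\tfrac12TV(\chi_E-\chi_F).
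\]
Let $m(s)=|E\cap B(x,s)|$. The choice $F=E\setminus B(x,s)$ gives $P(E,B(x,s))\leq3m'(s)$ for almost every $s<r$, which proves the upper bound. By the isoperimetric inequality, $cm^{1-1/N}\leq4m'$, so $m(r)\geq cr^N$ when $x\in\partial E$. The complement is treated with $F=E\cup B(x,s)$. The relative isoperimetric inequality gives the last bound.
\end{proof}

The hypothesis of the lemma holds in all balls $B\Subset\O$ of small enough radius, uniformly for the data $g+h$ with $\|h\|\leq1$. Indeed, for these data
\begin{equation}\label{etabound}
|\eta(v)|\leq\tfrac14TV(v)+C\|Av\|.
\end{equation}
Moreover $\|w\|_{L^1}\leq Cr\,TV(w)$ on $BV_c(B(x,r))$, so that $\|Aw\|\leq o(1)\,TV(w)$ as $r\to0$, by continuity of $A$ on $\B$. Consequently a calibrated set $E$ has neither density $0$ nor density $1$ at any point of $\partial E$. Federer's theorem \cite[Theorem 3.61]{AFP} then gives $\Ha^{N-1}(\partial E)=P(E)<\infty$.

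\section{Staircasing for the reconstruction problem}

\begin{deff}
For $u\in BV(\O)$, let $\Gamma_u$ be the support of $Du$ in $\O$. The \textit{plateaus} of $u$ are the connected components of $\O\setminus\Gamma_u$, and $K(u)$ is their number. We call $u$ a \textit{finite staircase} if $\Ha^{N-1}(\Gamma_u)<\infty$ and $K(u)<\infty$.
\end{deff}

\subsection{The plateaus are finitely many}

\begin{thm}\label{thm:finite}
Assume (H0) and let $f\in Y$ and $\s,\la>0$. Then $u=u(f+\s\xi)$ is almost surely a finite staircase, and
\[
\Ex K(u)\leq\frac1\s\,\Ex\sca{\xi}{Au}<\infty.
\]
\end{thm}

The proof rests on two lemmas about the linear span $W$ of the functions $\chi_E$, $E\in\Cal$. The first is deterministic.

\begin{lem}\label{lem:atoms}
Suppose that $d=\dim W<\infty$. Then $\Cal$ is finite. The complement in $\O$ of $\Gamma=\bigcup_{E\in\Cal}\partial E$ has exactly $d$ connected components $Q_1,\dots,Q_d$, whose indicators form a basis of $W$. Moreover, $\Gamma_u\subset\Gamma$ and $u$ is a finite staircase with $K(u)\leq d$.
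\end{lem}

\begin{proof}
The space $W$ is a subalgebra of $L^\infty(\O)$ containing the constants. It is therefore spanned by the indicators of a partition of $\O$ into $d$ sets of positive measure, which we call atoms. Hence $\Cal$ is finite, and $\Gamma$ is closed in $\O$ with $\Ha^{N-1}(\Gamma)<\infty$. Up to a negligible set, each atom is a union of components of $\O\setminus\Gamma$.

Fix an atom $Q$. Let $E$ be the smallest calibrated set containing $Q$, and $F$ the largest one disjoint from $Q$. Every other atom is separated from $Q$ by some calibrated set, so $E\setminus F=Q$. Thus $F$ and $F\cup Q=F\cup E$ are both calibrated.

Suppose that $Q$ is the disjoint union of two nonempty unions of components, $Q'$ and $Q''$. They have finite perimeter, since their boundaries in $\O$ lie in $\Gamma$. A point of $\O$ common to their reduced boundaries would belong to $\partial E'$ for some $E'\in\Cal$, and $Q$ would have density one there. This contradicts the density estimates, because $Q$ lies in $E'$ or in its complement. Writing perimeters as sums of areas of interfaces \cite[Theorem 4.17]{AFP}, we obtain
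\[
P(F\cup Q')+P(F\cup Q'')=P(F)+P(F\cup Q)=\eta(\chi_{F\cup Q'})+\eta(\chi_{F\cup Q''}).
\]
By \eqref{EL}, $F\cup Q'$ is calibrated, which is impossible as $Q$ is an atom. So each atom is a single component.

Almost all superlevel sets of $u$ are calibrated, so $u$ is constant on each $Q_i$ and $\Gamma_u\subset\Gamma$. Since $\Gamma$ is negligible, every plateau contains some $Q_i$.
\end{proof}

\begin{lem}\label{lem:stein}
Let $g=f+\s\xi$. Almost surely, there is a bounded linear operator $L$ on $Y$ such that
\[
Lh=\lim_{t\to0}\frac{Au(g+th)-Au(g)}{t},\qquad\sca{Lh}{h}\geq0\qquad\text{for all }h\in Y.
\]
It is the identity on $AW$, and $\Ex\tr L=\s^{-1}\Ex\sca{\xi}{Au}<\infty$.
\end{lem}

Here $\tr L=\sum_n\sca{Le_n}{e_n}$ is the trace of the nonnegative operator $(L+L^*)/2$, so it does not depend on the basis.

\begin{proof}
By \eqref{firm}, the map $h\mapsto Au(g+h)$ is monotone and $1$-Lipschitz. Apply Rademacher's theorem for Hilbert-valued maps in the variables $\xi_1,\dots,\xi_n$, and then Fubini's theorem. Almost surely, for every $n$, the restriction of this map to the span of $e_1,\dots,e_n$ is differentiable at $0$. The Lipschitz bound extends the derivative, and the convergence of the difference quotients, to all of $Y$.

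Let $E\in\Cal$ and $t>0$. Then
\[
TV(u+t\chi_E)\leq TV(u)+tP(E)=\eta(u+t\chi_E)\leq TV(u+t\chi_E).
\]
So $u+t\chi_E$ satisfies \eqref{EL} for the datum $g+tA\chi_E$, with the same $\eta$. It is the minimizer for this datum, and $LA\chi_E=A\chi_E$.

From $\E(u)\leq\E(0)$ and \eqref{noise} with $\e=\la/(2\s)$ we get
\[
\la\,TV(u)+\tfrac12\|Au\|^2\leq2(\|f\|+\s X_\e)^2.
\]
Hence $\Ex\|u\|_{BV}^2<\infty$. The function $\sca{e_j}{Au}$ is Lipschitz in $\xi_j$, with derivative $\s\sca{Le_j}{e_j}$. Gaussian integration by parts gives
\[
\s\,\Ex\sum_{j\leq n}\sca{Le_j}{e_j}=\Ex\sum_{j\leq n}\xi_j\sca{e_j}{Au}.
\]
The left-hand side increases to $\s\,\Ex\tr L$. The sum on the right differs from $\sca{\xi}{Au}$ by at most $\|u\|_{BV}$ times the $C(\B)$ norm of the remainder of the series. By Lemma \ref{lem:noise} and the Cauchy--Schwarz inequality, its expectation converges to the finite number $\Ex\sca{\xi}{Au}$.
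\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Since $A$ is injective, Lemma \ref{lem:stein} gives $\dim W=\dim AW\leq\tr L<\infty$ almost surely. By Lemma \ref{lem:atoms}, $u$ is a finite staircase with $K(u)\leq\tr L$.
\end{proof}

\begin{rmq}
$(i)$ The condition $\beta>0$ cannot be relaxed. Suppose that $\|Av\|\asymp\na{v}$ on $C_c^\infty(\O)$, with $a\geq0$ and $\beta\leq0$. Take $x_0\in\O$ and a nonzero test function $\psi$ with enough vanishing moments. For large $j$, the functions $\psi_j=2^{j(a+N/2)}\psi(2^j(\cdot-x_0))$ satisfy $TV(\psi_j)=C2^{j\beta}\leq C$ and $\|A\psi_j\|\asymp1$, while $A\psi_j\rightharpoonup0$. The family $(A\psi_j)$ is not relatively compact, so $\sup_j|\sca{\xi}{A\psi_j}|=\infty$ almost surely, by Sudakov's minoration and the zero-one law. Thus $\inf\E=-\infty$.

$(ii)$ Under (H1) the edges are regular. The moment bound of Lemma \ref{lem:noise} shows that almost surely $X_\e=O(\e^{-N/\beta})$ along $\e=2^{-j}$. If $w\in BV_c(B(x,r))$, then $|\hat w(k)|\leq C\min(r,|k|^{-1})TV(w)$, so $\na{w}\leq Cr^\gamma TV(w)$ for $0<\gamma<\min(1,\beta)$. Optimizing $\e$ in \eqref{noise} gives $|\eta(w)|\leq O(r^{2\alpha})TV(w)$ for some $\alpha>0$. Calibrated sets thus minimize the perimeter in small balls of radius $r$ up to an error $O(r^{N-1+2\alpha})$. By Tamanini's theorem \cite{Tamanini}, $\Gamma_u$ is a finite union of $C^{1,\alpha}$ hypersurfaces, apart from a singular set of dimension at most $N-8$.
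\end{rmq}

\subsection{Dependency of the number of plateaus on \texorpdfstring{$\la$ and $\s$}{the parameters}}

\begin{thm}\label{thm:count}
Let $f=Au_0$ with $u_0\in BV(\O)$, let $M\geq\max(TV(u_0),\s)$, and set
\[
\la_c=\s(\s/M)^{\beta/(N+\beta)}.
\]
Under (H1), for every $\la>0$,
\[
\Ex K(u)\leq C\Big(\frac{\s}{\min(\la,\la_c)}\Big)^{N/\beta}.
\]
Under (H2), for every $\la\leq\la_c$,
\[
c\,(\s/\la)^{N/\beta}\leq\Ex K(u)\leq C\,(\s/\la)^{N/\beta}.
\]
The constants depend only on $\O$, $a$ and $A$.
\end{thm}

\begin{proof}[Proof of the upper bound]
Let $v=u-u(f)$ and $G=\s\sca{\xi}{Av}$. Since $u(f)$ is deterministic, Theorem \ref{thm:finite} gives $\Ex K(u)\leq\s^{-2}\Ex G$. As in \eqref{firm}, $\|Av\|^2\leq G$. Comparing $u(f)$ with $u_0$, and then $u$ with $u(f)$, we find $TV(u(f))\leq M$ and
\begin{equation}\label{basic}
\la\,TV(u)+\tfrac12\|Au-f\|^2\leq\la M+G.
\end{equation}
By \eqref{noise}, $G\leq\s\e(2M+G/\la)+\s X_\e\sqrt G$. Take $\e=\min(\la,\la_c)/(2\s)$. Then $G\leq8\s\e M+4\s^2X_\e^2$, and $\e M\leq\s\e^{-N/\beta}$ by the definition of $\la_c$. Hence $\Ex G\leq C\s^2\e^{-N/\beta}$.
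\end{proof}

For the lower bound we show that a ball of radius $(\la/\s)^{1/\beta}$ has a fixed chance of containing a whole plateau. We first treat a ball of radius one, writing $B_r=B(0,r)$.

Fix an integer $m\geq a+1$ and $\phi\in C_c^\infty(B_1)$ with $\hat\phi(k)=1+O(|k|^m)$, where $\hat\phi(0)=\int\phi$. Put $\phi_\ell=\ell^{-N}\phi(\cdot/\ell)$ and $w^\sharp=w-\phi*w$. For $w\in BV_c(B_1)$ and $0<\ell\leq1$ we have
\begin{align}
\|w^\sharp\|_{\dot H^{-a}}+TV(\phi*w)&\leq C\na{w},\label{F1}\\
\na{w-\phi_\ell*w}&\leq C\ell^\beta\,TV(w),\label{F2}\\
\|w\|_{L^1}&\leq C\ell\,TV(w)+C\ell^{-a}\na{w}.\label{F3}
\end{align}
The first two follow from Plancherel's formula and $|\hat w(k)|\leq TV(w)/|k|$. The bound on $w^\sharp$ needs no condition on the support. For the third, estimate $w-\phi_\ell*w$ in $L^1$ and $\phi_\ell*w$ in $L^2$.

\begin{lem}[Creation of a plateau]\label{lem:create}
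Suppose that $\la=1$, that $B_2\Subset\O$, and that
\begin{equation}\label{scaled}
c_0\na{v}\leq\|Av\|\leq C_0\|v\|_{\dot H^{-a}}\qquad\text{for all }v\in BV(\O).
\end{equation}
For every $\Lambda\geq1$ there is $h\in Y$, with norm bounded in terms of $\Lambda,N,a,c_0,C_0$ only, that has the following property. If $g$ is admissible, if
\begin{equation}\label{good}
|Du|(B_1)\leq\Lambda,\qquad|\eta(w)|\leq\tfrac18TV(w)+\Lambda\na{w}\quad\text{for all }w\in BV_c(B_1),
\end{equation}
and if $u'=u(g+h)$ is a finite staircase, then $u'$ has a plateau contained in $B_1$.
\end{lem}

\begin{proof}
Let $\psi=\phi-\phi_{1/2}$, so that $\psi\neq0$ and $\hat\psi(k)=O(|k|^m)$. Set
\[
\Psi=\Theta R^{2a+1}\psi(R\,\cdot),\qquad h=A\Psi.
\]
We shall first fix $\Theta$, and then take $R$ large with $R^\beta\geq\Lambda$. The constants below do not depend on $R$, $\O$ or $g$. By scaling, $\|h\|\leq C\Theta R^\beta$ and $TV(\Psi)=C\Theta R^{2\beta}$.

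\smallskip\noindent\textit{Step 1: $u'$ has a large variation in $B_{1/R}$.}
Let $v=u'-u$. By \eqref{firm} and \eqref{EL},
\[
\|h-Av\|^2\leq\sca{h-Av}{h}=(\eta'-\eta)(\Psi)\leq2\,TV(\Psi).
\]
Hence $\na{v-\Psi}\leq C\sqrt\Theta R^\beta$. We test with $\psi(R\,\cdot)$, which has mean zero and $H^a$ norm at most $CR^{a-N/2}$. With the Poincar\'e inequality this gives
\[
\frac CR\,|Dv|(B_{1/R})\geq\int v(x)\psi(Rx)\,dx\geq(c\Theta-C\sqrt\Theta)R^{2\beta-1}.
\]
Fix $\Theta$ so large that $|Dv|(B_{1/R})\geq2R^{2\beta}$. From now on constants may depend on $\Theta$. By \eqref{good},
\begin{equation}\label{inner}
|Du'|(B_{1/R})\geq R^{2\beta}.
\end{equation}

\noindent\textit{Step 2: the variation in $B_{1/2}$ is comparable.}
For $w\in BV_c(B_1)$ write $(\eta'-\eta)(w)=(\eta'-\eta)(\phi*w)+\sca{h-Av}{Aw^\sharp}$. Then \eqref{EL}, \eqref{F1} and \eqref{good} yield
\begin{equation}\label{etaprime}
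|\eta'(w)|\leq\tfrac18TV(w)+CR^\beta\na{w}.
\end{equation}
Let $\bar u$ be the mean of $u$ on $B_1$ and $U=(u-\bar u)\chi_{B_1}+v$. Then $U=u'-\bar u$ on $B_1$, and $\na{U}\leq C\Lambda+C\|h\|\leq CR^\beta$. Set $\Phi(s)=\|U\|_{L^1(B_s)}+|Du'|(B_s)$.

Let $1/2\leq s<t\leq1$. Choose a cutoff $\zeta\in C_c^\infty(B_t;[0,1])$ equal to one on $B_s$, with $\|\zeta\|_{C^{m+1}}\leq Z:=C(t-s)^{-m-1}$. By \eqref{EL}, $TV(u')\leq TV(u'-\zeta U)+\eta'(\zeta U)$. Together with \eqref{etaprime}, this gives
\[
\tfrac78\int\zeta\,|Du'|\leq\tfrac98\|U\nabla\zeta\|_{L^1}+CR^\beta\na{\zeta U}.
\]
If $\omega$ is $\zeta$ or one of its first derivatives, then $\na{\omega U}\leq CZR^\beta$, and \eqref{F3} gives
\[
\|\omega U\|_{L^1}\leq C\ell Z\,\Phi(t)+C\ell^{-a}ZR^\beta.
\]
Taking $\ell=c/Z$ with $c$ small, we obtain
\[
\Phi(s)\leq\tfrac12\Phi(t)+C(t-s)^{-(m+1)(a+1)}R^{2\beta}.
\]
Since $\Phi$ is bounded, the usual iteration \cite[Lemma 6.1]{Giusti} absorbs the first term on the right. Therefore
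\begin{equation}\label{outer}
|Du'|(B_{1/2})\leq C_1R^{2\beta}.
\end{equation}

\noindent\textit{Step 3: density estimates at scale $1/R$.}
Let $x\in B_{1/2}$, $r\leq\ell\leq1/8$ and $w\in BV_c(B(x,r))$. Then $TV(\phi_\ell*w)\leq C\ell^{-1}\|w\|_{L^1}\leq C(r/\ell)TV(w)$. Apply \eqref{EL} to $\phi_\ell*w$, and \eqref{etaprime} and \eqref{F2} to $w-\phi_\ell*w$. We get
\[
|\eta'(w)|\leq\big(\tfrac18+Cr/\ell+C(R\ell)^\beta\big)TV(w).
\]
Choose $\ell=c_1/R$ and then $r=c_2/R$ so that the bracket is at most $1/2$. Lemma \ref{lem:density} now applies to $\eta'$ in every ball $B(x,r)$ with $x\in B_{1/2}$.

\smallskip\noindent\textit{Step 4: conclusion.}
By \eqref{inner}, \eqref{outer} and the coarea formula, some superlevel set $E$ of $u'$ is calibrated by $\eta'$ and satisfies
\[
P(E,B_{1/2})<2C_1P(E,B_{1/R})\leq CR^{1-N}.
\]
For the last bound we covered $B_{1/R}$ by a bounded number of balls of radius $r$.

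Suppose that $\partial E$ meets every sphere $\partial B_s$ with $1/8\leq s\leq1/4$. Then $B_{1/2}$ contains at least $cR$ disjoint balls of radius $r$ centered on $\partial E$, so $P(E,B_{1/2})\geq cR^{2-N}$. This is false once $R$ is large. Hence one of these spheres, say $S$, misses $\partial E$, and $\chi_E$ is constant near $S$. Since $P(E,B_{1/R})>0$, the function $\chi_E$ takes its other value on some plateau of $u'$ that meets $B_{1/R}$. This plateau is connected and cannot meet $S$, so it lies in $B_1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:count}]
Let $\rho=(\la/\s)^{1/\beta}\leq1$. As $K(u)\geq1$, we may suppose that $\rho$ is small. We have $\la M\leq\s^2\rho^{-N}$, so \eqref{basic} and the bound on $\Ex G$ give
\[
\Ex\big[\la\,TV(u)+\|Au-f\|^2\big]\leq C\s^2\rho^{-N}.
\]
Set $\tilde v(x)=\s^{-1}\rho^{a+N/2}v(\rho x)$ on $\O/\rho$, and $\tilde A\tilde v=Av/\s$. Then
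\[
\la\,TV(v)=\s^2TV(\tilde v),\qquad\|\tilde A\tilde v\|^2\asymp\int|\widehat{\tilde v}(k)|^2(\rho^2+|k|^2)^{-a}dk.
\]
After dividing the energy by $\s^2$ and dropping the tildes, we have $\la=\s=1$, and \eqref{scaled} holds with constants independent of $\rho$. The new domain compactly contains $n\geq c\rho^{-N}$ balls $B(x_i,2)$ with distinct centers $x_i\in5\mathbb Z^N$. With $e=f-Au$, we have $\Ex[TV(u)+\|e\|^2]\leq Cn$.

Let us check that \eqref{good} often holds in $B^i=B(x_i,1)$. For $w\in BV_c(B^i)$,
\[
\eta(w)=\eta(\phi*w)+\sca{\xi}{Aw^\sharp}+\sca{e}{Aw^\sharp}.
\]
The first term is bounded by $C\na{w}$, by \eqref{EL} and \eqref{F1}. For the second, apply Lemma \ref{lem:noise} on $B^i$ to the operator $w\mapsto Aw^\sharp$. It gives the bound $\frac18TV(w)+X_i\na{w}$, with $\Ex X_i^2\leq C$.

Let $b_i$ be the norm of the third term, as a linear form on $(BV_c(B^i),\na{\cdot})$. For $w_i\in BV_c(B^i)$,
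\[
\sum_i\sca{e}{Aw_i^\sharp}\leq C\|e\|\,\Big\|\sum_iw_i\Big\|_{H^{-a}}\leq C\|e\|\Big(\sum_i\na{w_i}^2\Big)^{1/2}.
\]
The last inequality is dual to $\sum_i\|\zeta(\cdot-x_i)F\|_{H^a}^2\leq C\|F\|_{H^a}^2$ for a fixed cutoff $\zeta$, which is clear for integer $a$ and follows in general by interpolation. Hence $\sum_ib_i^2\leq C\|e\|^2$, and altogether
\[
\sum_i\Ex\big[|Du|(B^i)+X_i^2+b_i^2\big]\leq Cn.
\]
Let $p_i$ be the probability that \eqref{good} holds in $B^i$. By Markov's inequality there is $\Lambda$, independent of $\rho$, such that $\sum_ip_i\geq n/2$.

Let $h_i$ be the deterministic shift given by Lemma \ref{lem:create} for $B^i$, and let $S_i$ be the event that $u$ has a plateau contained in $B^i$. By Theorem \ref{thm:finite}, $u(g+h_i)$ is almost surely a finite staircase. The lemma and the Cameron--Martin formula give
\[
p_i\leq\Ex\big[\chi_{S_i}\,e^{\sca{\xi}{h_i}-\|h_i\|^2/2}\big]\leq\Pb(S_i)^{1/2}e^{\|h_i\|^2/2}.
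\]
The balls are disjoint, so $\Ex K(u)\geq\sum_i\Pb(S_i)\geq c\sum_ip_i^2\geq cn$.
\end{proof}

\section{The reconstruction problem in the plane}\label{sec:plane}

In this section $N=2$ and $A$ satisfies (H2) with $0<a\leq1/2$. The main example is the Radon transform, for which $a=1/2$.

\subsection{The plateaus are the degrees of freedom}

Here the inequality of Theorem \ref{thm:finite} is an equality.

\begin{thm}\label{thm:dof}
Let $f\in Y$ and $\s,\la>0$. Almost surely, $L$ is the orthogonal projection onto the span of the vectors $A\chi_Q$, where $Q$ ranges over the plateaus of $u$. In particular,
\[
\Ex K(u)=\frac1\s\,\Ex\sca{\xi}{Au}.
\]
\end{thm}

\begin{proof}
Fix an admissible realization of $g$ for which $L$ exists and has finite trace. We use the notation of Lemma \ref{lem:atoms}. For $h\in Y$, let $u_t$ and $\eta_t$ correspond to $g+th$.

\smallskip\noindent\textit{Step 1: flat zones stay flat.}
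We argue as in \cite{CDPP}. Let $t_k\downarrow0$ and let $E_k$ be calibrated by $\eta_{t_k}$. The perimeters $P(E_k)$ are bounded, by \eqref{etabound} and $\|A\chi_{E_k}\|\leq C\|\chi_{E_k}\|_{L^2}$. A subsequence thus converges in $L^1$ to a set $E$. By \eqref{firm},
\[
P(E)\leq\liminf P(E_k)=\lim\eta_{t_k}(\chi_{E_k})=\eta(\chi_E),
\]
so $E\in\Cal$. The density estimates are uniform in $k$. Hence any limit in $\O$ of points $x_k\in\partial E_k$ belongs to $\partial E\subset\Gamma$. It follows that on each connected open set $U\Subset Q_i$, the function $u_t$ is constant for all small $t>0$.

\smallskip\noindent\textit{Step 2: the range of $L$ is $AW$.}
By (H2), $(u_t-u)/t$ converges in $H^{-a}(\R^2)$ to a distribution $v_h$. It vanishes outside $\overline\O$, and by Step 1 it equals a constant $\gamma_i$ on each $Q_i$. Therefore $v_h-\sum_i\gamma_i\chi_{Q_i}$ belongs to $H^{-1/2}(\R^2)$ and is supported in $\Gamma\cup\partial\O$.

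This is a compact set of finite length. Such a set has zero $H^{1/2}$ capacity: there are test functions $\varphi_k$, each equal to one near it, that tend to zero in $H^{1/2}$ \cite[Theorem 5.1.9 and Corollary 3.3.4]{AH}. Testing with $\varphi\varphi_k$ shows that it supports no nonzero element of $H^{-1/2}$. Thus $v_h\in W$ and $Lh=Av_h\in AW$. Since $L$ is the identity on $AW$ and has norm at most one, it is the orthogonal projection onto $AW$.

\smallskip\noindent\textit{Step 3: the sets $Q_i$ are the plateaus.}
Let $F\in\Cal$, and let $Q$ be a plateau on which $u=s$. We must show that $\partial F\cap Q=\emptyset$. Take $h=-A\chi_F$. Then $Lh=h$, so $v_h=-\chi_F$. By Step 1, $u_t=u-t\chi_F+o(t)$ uniformly on compact subsets of $\O\setminus\Gamma$.

Choose $s_t\in(s-2t/3,s-t/3)$ such that $\{u_t>s_t\}$ is calibrated by $\eta_t$. These sets converge in $L^1$ to
\[
E=\{u>s\}\cup(\{u=s\}\setminus F),
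\]
so $E\in\Cal$ by Step 1. The four sets in \eqref{submod} are then calibrated. Both sides have the same mass, so they are equal as measures. In $Q$ the left-hand side vanishes, because $E$ and $F$ are complementary there. Hence $|D\chi_F|(Q)=0$.

We conclude that $\Gamma=\Gamma_u$ and $K(u)=\dim W=\tr L$. Lemma \ref{lem:stein} gives the identity.
\end{proof}

\begin{rmq}
Since $\sca{g}{Au}=\|Au\|^2+\la\,TV(u)$, the theorem yields
\[
\Ex\|Au-f\|^2=\|f\|^2+\Ex\big[2\s^2K(u)-\|Au\|^2-2\la\,TV(u)\big].
\]
Counting plateaus thus gives an unbiased estimate of the risk, up to a constant independent of $\la$.
\end{rmq}

\subsection{Staircasing of a smooth ramp}

We call \textit{ramp} a nonzero function $u_*\in C_c^\infty(\O)$ for which there is a field $z\in C_c^\infty(\O;\R^2)$ with $|z|\leq1$ and $z\cdot\nabla u_*=|\nabla u_*|$. Examples are the nonzero functions $F\circ\varphi$, where $\varphi\in C_c^\infty(\O)$, $F$ is smooth and nondecreasing, $F(0)=0$, and $F'$ has compact support in the set of regular values of $\varphi$.

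By (H2) there is $p\in Y$ such that $\sca{p}{Av}=\int_\O z\cdot Dv$ for all $v\in BV(\O)$. By \eqref{EL}, the reconstruction from the noiseless datum $Au_*+\la p$ is exactly $u_*$. For this datum, all the edges are created by the noise.

\begin{thm}\label{thm:ramp}
Let $u_*$ be a ramp. For $0<\s\leq1$ and $\la>0$, set
\[
n=\max\Big\{(\s/\la)^{\frac2a},\ \big(\s^{2-2a}\la^{1+a}\big)^{-\frac1{a+3}},\ \s^{-\frac2{2a+3}}\Big\}.
\]
There are constants $c,C$, depending only on $\O$, $A$, $u_*$ and $z$, such that
\[
c\,n\leq\Ex K(u)\leq C\,n\qquad\text{whenever}\quad\|f-Au_*-\la p\|\leq c\,\s\sqrt n.
\]
\end{thm}

The theorem applies to $f=Au_*+\la p$ for every $\la$. It applies to $f=Au_*$ as long as $\la\|p\|\leq c\s\sqrt n$, which for the Radon transform holds when $\la\leq c'\s^{12/17}$.

The number $n$ counts cells of width $\delta$ across the level lines of $u_*$ and length $\ell$ along them. Let $\la_1=\s^{(2a+2)/(a+2)}$ and $\la_2=\s^{4a/(2a+3)}$, and define
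\[
\begin{array}{llll}
\text{(I)}&\la\leq\la_1:&\delta=(\la/\s)^{1/a},&\ell=\delta,\\[2pt]
\text{(II)}&\la_1<\la<\la_2:&\delta=(\s^2\la^{-1/2})^{1/(a+3)},&\ell=\la^{1/2}\delta^{-a},\\[2pt]
\text{(III)}&\la\geq\la_2:&\delta=\s^{2/(2a+3)},&\ell=1.
\end{array}
\]
In all three cases $\delta\leq\ell\leq1$ and
\begin{equation}\label{cells}
n=\frac1{\delta\ell},\qquad\s\delta^{a-3/2}\ell^{3/2}\leq\la,\qquad\delta^{2a+3}\ell\leq\s^2.
\end{equation}
The last inequality is an equality in cases (II) and (III).

We need a version of \eqref{noise} adapted to elongated cells. Let $z^\perp$ be the rotation of $z$ by a right angle, and set
\[
T(v)=\int_\O|z^\perp\cdot Dv|+|Dv|(\{|z|<1/2\}).
\]

\begin{lem}\label{lem:aniso}
Let $0<\delta\leq\ell\leq1$ be arbitrary and $\e=\delta^{a+1/2}\ell^{-1/2}$. There is a random variable $X$ with $\Ex X^2\leq C/(\delta\ell)$ such that, almost surely,
\[
|\sca{\xi}{Av}|\leq C\e\Big(TV(v)+\frac\ell\delta\,T(v)\Big)+X\|Av\|\qquad\text{for all }v\in BV(\O).
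\]
\end{lem}

\begin{proof}
We may suppose that $\delta$ and $\ell$ are powers of two.

\smallskip\noindent\textit{Step 1: straightening.}
Take a finite smooth partition of unity on $\overline\O$ of the following kind. One function is supported in $\{|z|<1/2\}$, and for it we keep the Cartesian coordinates. Each of the others is compactly supported in a smooth chart inside $\O$ in which $z^\perp=\partial_{y_1}$. It suffices to estimate $\sca{\xi}{A(\zeta v)}$ for each function $\zeta$ of the partition.

Let $w$ be $\zeta v$ read in the chart and extended by zero. Then $\na{w}\asymp\na{\zeta v}\leq C\|Av\|$, and
\begin{equation}\label{Phi}
\Phi:=|D_2w|(\R^2)+\frac\ell\delta|D_1w|(\R^2)\leq C\Big(TV(v)+\frac\ell\delta\,T(v)+\frac\ell\delta\|v\|_{L^1}\Big).
\end{equation}
The map $w\mapsto A(\zeta v)$ extends to a bounded operator $A':H^{-a}(\R^2)\to Y$. As in \eqref{F3}, $\|v\|_{L^1}\leq C\delta\,TV(v)+C\delta^{-a}\|Av\|$. So $\e$ times the last term of \eqref{Phi} is at most $C\e\,TV(v)+C(\delta\ell)^{-1/2}\|Av\|$. It remains to prove that
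\begin{equation}\label{flat}
|\sca{\xi}{A'w}|\leq C\e\Phi+CX\na{w},\qquad\Ex X^2\leq C/(\delta\ell).
\end{equation}

\noindent\textit{Step 2: wavelet expansion.}
Take an orthonormal basis of $L^2(\R)$ made of compactly supported $C^2$ wavelets at levels $j\geq0$, the scaling functions being placed at level $0$ \cite{Meyer}. Let $\psi_I$ be the tensor products, and $(j_1,j_2)$ the pair of levels of $I$. We keep only the indices whose support meets the fixed bounded set that carries $w$. There are at most $C2^{j_1+j_2}$ of them at each pair of levels. Put
\[
d_I=2^{-a\max(j_1,j_2)}\int w\psi_I,\qquad\gamma_I=2^{a\max(j_1,j_2)}\sca{\xi}{A'\psi_I}.
\]
Use the wavelet characterization of $H^a(\R)$ in each variable, and then duality. This shows that $\sum_Id_I^2\asymp\na{w}^2$ and that the Gaussian variables $\gamma_I$ have bounded variances.

Write $2^{j_1}=2^{m_1}/\ell$ and $2^{j_2}=2^{m_2}/\delta$, and let $\mu=\max(m_1,m_2)$. We integrate by parts in either variable, using $\|w\|_{L^1}\leq C|D_iw|(\R^2)$ instead when $j_i=0$. For a fixed pair of levels we get
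\begin{equation}\label{coeff}
\begin{aligned}
\sum_I|d_I|&\leq C\,2^{(j_1+j_2)/2-aj_2}\min_{i=1,2}2^{-j_i}|D_iw|(\R^2)\\
&\leq C\e\,2^{m_1/2+(1/2-a)m_2-\mu}\,\Phi\leq C\e\,2^{-a\mu}\Phi,
\end{aligned}
\end{equation}
where we used $a\leq1/2$.

At a fixed pair of levels, $\Ex\max_I|\gamma_I|\leq C(1+j_1+j_2)^{1/2}$. By \eqref{coeff} with $\delta=\ell=1$, the series $\sum_Id_I\gamma_I$ almost surely converges absolutely and uniformly for $v\in\B$. For each fixed $v$ its sum is almost surely $\sca{\xi}{A'w}$. By continuity this holds for all $v$ at once.

\smallskip\noindent\textit{Step 3: thresholding.}
Set $t_I=\mu$ if $\mu>0$ and $\min(m_1,m_2)>-2\mu$, and $t_I=0$ otherwise. Let $X^2=\sum_I(|\gamma_I|-t_I)_+^2$. For each $\mu\geq1$, at most $6\mu$ pairs of levels have $t_I=\mu$. By \eqref{coeff},
\[
\sum_I|d_I\gamma_I|\leq\sum_It_I|d_I|+X\Big(\sum_Id_I^2\Big)^{1/2}\leq C\e\Phi\sum_{\mu\geq1}\mu^22^{-a\mu}+CX\na{w}.
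\]
Each pair of levels carries at most $C2^{m_1+m_2}/(\delta\ell)$ indices, so
\[
\Ex X^2\leq\frac C{\delta\ell}\Big(\sum_{m_1,m_2\leq0}2^{m_1+m_2}+\sum_{\mu\geq1}2^{-\mu}+\sum_{\mu\geq1}4^\mu e^{-c\mu^2}\Big)\leq\frac C{\delta\ell}.
\]
This proves \eqref{flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ramp}]
Let $b=f-Au_*-\la p$, $v=u-u_*$ and $G=\s\sca{\xi}{Av}$. By Theorem \ref{thm:dof}, we have to show that $\Ex G\asymp\s^2n$. As in \cite{BO}, we use the Bregman distance $\Br(w)=TV(w)-\int_\O z\cdot Dw\geq0$. For all $w\in BV(\O)$,
\begin{equation}\label{bregman}
\E(u_*+w)-\E(u_*)=\la\Br(u_*+w)+\tfrac12\|Aw\|^2-\sca{b+\s\xi}{Aw}.
\end{equation}

\noindent\textit{Step 1: upper bound.}
Since $\E(u)\leq\E(u_*)$,
\begin{equation}\label{ramp1}
\la\Br(u)+\tfrac14\|Av\|^2\leq G+\|b\|^2.
\end{equation}
Also $TV(u)=\Br(u)+\int_\O z\cdot Du\leq\Br(u)+C+C\|Av\|$. Write $Du=\nu|Du|$. We have $|\nu-z|^2\leq2(1-z\cdot\nu)$ and $T(u_*)=0$, so
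\[
T(v)=T(u)\leq3\int_\O|\nu-z|\,|Du|\leq3\big(2\,\Br(u)\,TV(u)\big)^{1/2}.
\]
Hence $(\ell/\delta)T(v)\leq C\,TV(u)+C(\ell/\delta)^2\Br(u)$.

Apply Lemma \ref{lem:aniso} to the pair $(\kappa\delta,\kappa\ell)$, where $\kappa\in(0,1)$. Now $\e=\kappa^a\delta^{a+1/2}\ell^{-1/2}\leq1$. By \eqref{cells}, $\e\leq\s n$ and $\s\e(\ell/\delta)^2\leq\kappa^a\la$. Therefore
\[
G\leq C\s^2n+C\kappa^a\la\Br(u)+\s(X+C)\|Av\|,\qquad\Ex X^2\leq C\kappa^{-2}n.
\]
Fix $\kappa$ with $C\kappa^a\leq1/2$. Young's inequality and \eqref{ramp1} give $G\leq C\s^2(n+X^2)+\|b\|^2$. Thus $\Ex G\leq C\s^2n$.

\smallskip\noindent\textit{Step 2: lower bound.}
Since $K(u)\geq1$, we may suppose that $n$ is large. By \eqref{bregman} and the minimality of $u$, for every $w$,
\begin{equation}\label{ramp2}
G+\tfrac12\|b\|^2\geq\sca{b+\s\xi}{Aw}-\tfrac12\|Aw\|^2-\la\Br(u_*+w).
\end{equation}
Let $\kappa$ be a new small constant. In case (I) we multiply $\delta=\ell$ by $\kappa^{-1/a}$, so that $\la=\kappa\s\delta^a$. In the other cases $\delta$ and $\ell$ are unchanged. Set $n'=1/(\delta\ell)\geq\kappa^{2/a}n$.

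By Sard's theorem, the range of $u_*$ contains a compact interval $J$ of regular values with nonempty interior. A component of $u_*^{-1}(J)$ has smooth coordinates $(y_1,y_2)\in(\R/\mathbb Z)\times J$ with $y_2=u_*$. Fix a nonzero $\theta\in C_c^\infty(0,1)$. In this annulus we place at least $cn'$ functions with disjoint supports, of the form
\[
\psi_i(y)=\theta\Big(\frac{y_1-r_i}\ell\Big)\,\theta'\Big(\frac{y_2-s_i}\delta\Big).
\]
In case (III) we omit the first factor. By interpolation, $\|\psi_i\|_{H^a}\leq C\delta^{-a}\|\psi_i\|_{L^2}$. Hence by duality $\|A\psi_i\|\geq c\,\delta^a(n')^{-1/2}$. Any sum $\sum_i\pm\psi_i$ is bounded, and is $\delta$ times the $y_2$-derivative of a bounded function supported in the annulus. Its $H^{-1}$ norm is thus at most $C\delta$, and its $H^{-a}$ norm at most $C\delta^a$.

We use \eqref{ramp2} with
\[
w=\tau\sum_i\operatorname{sgn}\big(\sca{\xi}{A\psi_i}\big)\psi_i,\qquad\tau=\kappa\s\delta^{-a}\sqrt{n'}.
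\]
The preceding estimates and the symmetry of $\xi$ give
\[
\s\,\Ex\sca{\xi}{Aw}\geq c\kappa\s^2n',\qquad\|Aw\|^2\leq C\kappa^2\s^2n',\qquad\Ex\sca{b}{Aw}=0.
\]
We claim that $\la\Br(u_*+w)\leq C\kappa^2\s^2n'$ as well. In case (I),
\[
\la\Br(u_*+w)\leq2\la\,TV(w)\leq C\la\tau/\delta=C\kappa^2\s^2n'.
\]
In cases (II) and (III), \eqref{cells} gives $\s^2n=\delta^{2a+2}$ and $\tau=\kappa\delta$, so $|\nabla w|\leq C\kappa$. For small $\kappa$, the vector $V=\nabla(u_*+w)$ satisfies $z\cdot V\geq c$ on the annulus, where $|z|=1$. Consequently
\[
|V|-z\cdot V\leq C(z^\perp\cdot V)^2\leq C|\partial_{y_1}w|^2.
\]
In case (III) this vanishes. In case (II) it gives $\la\Br(u_*+w)\leq C\kappa^2\la\delta^2/\ell^2=C\kappa^2\delta^{2a+2}$. The claim follows.

Taking expectations in \eqref{ramp2}, we obtain $\Ex G+\frac12\|b\|^2\geq(c\kappa-C\kappa^2)\s^2n'$. We fix $\kappa$ so that the bracket is positive. If the constant in the assumption on $\|b\|$ is small enough, then $\Ex G\geq c\s^2n$.
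\end{proof}

\section{Conclusion and perspectives}

With white noise, total variation reconstructions are finite staircases for all the injective operators that make the data term continuous. For operators of finite order, we found the order of the expected number of plateaus whenever $\la\leq\la_c$, in every dimension. For planar tomography and weak planar blurs, we identified this number with the degrees of freedom and followed it on a smooth ramp through all values of $\la$.

When $N\geq3$ or $a>1/2$, we have only an upper bound for $\la>\la_c$. For $a>1/2$ a hypersurface supports nonzero elements of $H^{-a}$, so Step 2 in the proof of Theorem \ref{thm:dof} breaks down, and we do not know for which orders the identity persists. It would also be interesting to know whether $K(u)$, suitably normalized, converges in each of the three regimes, and whether the plateaus have a limiting distribution of shapes.

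\end{document}
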